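\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[]{Besicovitch Sets and the Discrepancy of Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Beck and Montgomery proved that any $N$ points in $\mathbb{T}^2$ have discrepancy $\gtrsim N^{1/4}$ with respect to disks, and Beck's upper bound from the 1980s is $N^{1/4}\sqrt{\log N}$. We show that this upper bound is not the truth: for every $N \geq 3$ there are $x_1, \dots, x_N \in \mathbb{T}^2$ such that, for all disks $D$,
$$ \left| \#\left\{ i : x_i \in D \right\} - N|D| \right| \lesssim N^{1/4} (\log N)^{3/16} (\log\log N)^{3/8}.$$
The exponent is also smaller than the exponent $1/4$ that Hardy's theorem forces on the square grid. The points come from copies of a stretched lattice, rotated according to a Besicovitch set so that every circle resonates with only a small fraction of the high frequencies.
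\end{abstract}

\maketitle

\section{Introduction and Main Results}
\subsection{Introduction}
How evenly can $N$ points in $\mathbb{T}^2 \cong [0,1]^2$ be distributed with respect to disks? We write
$$ \Delta(N) = \inf_{x_1, \dots, x_N \in \mathbb{T}^2} ~ \sup_{D} \left| \#\left\{ 1 \leq i \leq N : x_i \in D \right\} - N|D| \right|,$$
where $D$ ranges over all disks of radius at most $1/2$. The classical bounds are
$$ N^{1/4} \lesssim \Delta(N) \lesssim N^{1/4}\sqrt{\log N}.$$
The lower bound is due to Beck \cite{beck87} and Montgomery \cite{mont}. Montgomery's proof rests on the fact that the exponential sums $\sum_n e^{2\pi i \langle k, x_n \rangle}$ cannot be small for all low frequencies $k \neq 0$. Steinerberger \cite{stein} refined this estimate by a Riesz-type energy. The upper bound is due to Beck (see \cite{beck84, beckchen}). It is obtained by cutting the torus into $N$ small cells and choosing a random point in each. A circle crosses $\sim N^{1/2}$ cells, and the logarithm pays for a union bound over all circles.

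Both bounds are of the same size in $L^2$, so the question is entirely about the supremum. For half-planes, Matou\v{s}ek \cite{mat95} removed the logarithm by partial coloring. That argument does not apply to disks, which have one more parameter. Whether the logarithm is needed for disks and balls is still listed as open in \cite{beltran}, and we know of no published improvement of the upper bound.

\subsection{The result.} Our main result reduces the power of the logarithm from $1/2$ to $3/16$.

\begin{thm} For all $N \geq 3$,
$$ \Delta(N) \lesssim N^{1/4} (\log N)^{3/16} (\log\log N)^{3/8}.$$
\end{thm}

Random sampling is therefore not optimal, and neither is the square grid. Even if the conjectured exponent in the Gauss circle problem is correct, Hardy's $\Omega$-theorem \cite{hardy} shows that the grid has discrepancy $\gtrsim N^{1/4}(\log N)^{1/4}$ for infinitely many $N$.

Theorem 1 does not close the gap. We do not improve the lower bound, and we do not claim that $3/16$ is optimal.

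\subsection{Concentrated measures.} Throughout the paper
$$ R = \sqrt{N}, \qquad L = \log N, \qquad \ell = \log\log N, \qquad \Phi = L^{3/16}\ell^{3/8}, \qquad e(u) = e^{2\pi i u}.$$
We identify $\mathbb{R}^2$ with $\mathbb{C}$ and let $\sigma$ be the Lebesgue measure on $Q = [0,1]^2$. For a signed measure $\nu$ we set $\|\nu\| = \sup |\nu(D)|$, the supremum being over planar disks of radius at most $1$. The main work is to find a measure of small discrepancy that is already very close to being a point set.

\begin{thm} For all large $N$ there is an absolutely continuous measure $\rho$ on $Q$ with
$$ \| \rho - N\sigma \| \lesssim N^{1/4}\Phi \qquad \mbox{and} \qquad \rho = \rho_1 + \dots + \rho_n + \nu.$$
Here each $\rho_i$ is a probability measure supported in a disk of radius $1/(LR)$, and $\nu$ is a nonnegative measure of total mass $\lesssim NL^{-4}$.
\end{thm}

The measure is a patchwork of lattices. Random patchworks of lattices appear in Beck's work on convex sets \cite{beck88}. What matters here is how the patches are rotated: we use a random Besicovitch set, controlled by a critical branching process. This way of building small Besicovitch sets is known; see Peres \& Solomyak \cite{peres}, Bateman \& Katz \cite{bateman} and Chang, Shmerkin \& Suomala \cite{chang}. We prove the version that we need in \S 3.

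\subsection{Rational rotations.} The rotated lattices have to be commensurable, with a common period that is not too large. This requires a circle whose lattice points are very dense in angle.

\begin{thm} For every $M \geq 16$ there is a positive integer $q$ with
$$ \log q \lesssim \log M \, (\log\log M)^2$$
such that every point of the unit circle lies within $1/M$ of a point of the unit circle that belongs to $q^{-1}\mathbb{Z}[i]$.
\end{thm}

Since $q \gtrsim M$ is necessary, the bound on $\log q$ is optimal up to the double logarithms. Equidistribution on typical circles, at much coarser scales, is studied in \cite{erdoshall, fain}. Our proof adapts Linnik's use of the large sieve for least non-residues.

\subsection{What remains.} The restriction to bounded radii is essential for our construction. The points lie on long segments and are badly distributed with respect to half-planes. For the same reason we obtain nothing for caps on $\mathbb{S}^2$, where circles of every curvature occur. The basic question is the following.
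\begin{quote}
\textbf{Open problem.} Is $\Delta(N)/N^{1/4}$ unbounded?
\end{quote}

\section{Proof of Theorem 3}
\subsection{The Idea.} We multiply numbers $u = z/\overline{z}$ with $z \in \mathbb{Z}[i]$. Small Gaussian primes are cheap, but we cannot exclude that $u^m$ is close to $1$ for most of them when $m$ is large. The large sieve shows that there are few such exceptional $m$. A smaller number of larger primes then deals with most of the exceptions, and we iterate.

We use two standard facts. The first is the large sieve \cite{montvau}: if the $\alpha_j$ are $\kappa$-separated modulo $1$, then
$$ \sum_{m=1}^{M} \Big| \sum_j a_j e(m\alpha_j) \Big|^2 \leq (M + \kappa^{-1}) \sum_j |a_j|^2.$$
The second is Selberg's minorant \cite[Chapter 1]{mont}: for every arc $B \subset \mathbb{R}/\mathbb{Z}$ there is a trigonometric polynomial $P \leq 1_B$ of degree at most $M$ with $\int P = |B| - 1/(M+1)$.

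\subsection{The proof.}
\begin{proof}[Proof of Theorem 3] We may assume that $M$ is a large integer, and we set $T = \log M$. For $y \geq 5$, let $\mathcal{P}(y)$ contain one Gaussian prime of norm $p$ for each prime $p \leq y$ with $p \equiv 1 \pmod 4$. Then $\#\mathcal{P}(y) \gtrsim y/\log y$. Let $\beta_y(m)$ be the average of $(z/\overline{z})^m$ over $z \in \mathcal{P}(y)$, and let
$$ E(y) = \left\{ 1 \leq m \leq M : |\beta_y(m)| > 1/2 \right\}.$$

Suppose that $y \leq M^2$ and put $s = \lceil T/\log y \rceil$, so that $y^s \geq M$ and $s \log y \leq 3T$. By unique factorization, products $Z, Z'$ of different multisets of $s$ elements of $\mathcal{P}(y)$ satisfy $Z\overline{Z'} \neq Z'\overline{Z}$. Hence
$$ \left| Z/\overline{Z} - Z'/\overline{Z'} \right| \geq \frac{1}{|ZZ'|} \geq y^{-s}.$$
Each multiset has at most $s!$ orderings, so the large sieve applied to $\beta_y(m)^s$ gives
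$$ 4^{-s}\,\# E(y) \leq \sum_{m=1}^M |\beta_y(m)|^{2s} \leq \frac{(M + 2\pi y^s)\, s!}{(\#\mathcal{P}(y))^{s}} \leq (Cs\log y)^s \leq (3CT)^s.$$
Therefore
\begin{equation}\label{eq:exc}
\log(1 + \#E(y)) \lesssim \frac{T\log T}{\log y}.
\end{equation}

Let $y_j = 5^{2^j}$ and let $J \lesssim \log T$ be the first index with $y_J \geq M$. For $0 \leq j \leq J$, let $\mu_j$ be the uniform distribution on $\mathcal{P}(y_j)$ and let $E_j = E(y_j)$. Let $\mu_{J+1}$ be the law of the Gaussian integer nearest to $100Me^{i\theta}$, with $\theta$ uniform. Under $\mu_{J+1}$ we have $|\mathbb{E}(z/\overline{z})^m| \leq 1/2$ for all $1 \leq m \leq M$, so we put $E_{J+1} = \emptyset$. Finally, put $E_{-1} = \{1, \dots, M\}$.

For each $0 \leq j \leq J+1$ we draw $n_j$ independent samples from $\mu_j$, where $n_j$ is the least integer with $(1+\#E_{j-1})(3/4)^{n_j} \leq 1/T$. Call all these samples $z_1, \dots, z_n$, and set $u_i = z_i/\overline{z_i}$ and $q = \prod_i |z_i|^2$. The level $j=0$ contributes $O(T)$ to $\log q$. By \eqref{eq:exc}, each other level contributes $O(T\log T)$. Thus $\log q \lesssim T (\log T)^2$.

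Every $1 \leq m \leq M$ lies in $E_{j-1} \setminus E_j$ for some $j$. For that $j$, each sample of level $j$ satisfies $\mathbb{E}(1 + \re u_i^m)/2 \leq 3/4$. All factors below lie in $[0,1]$, so
$$ \mathbb{E} \sum_{m=1}^{M} \prod_{i=1}^{n} \frac{1 + \re u_i^m}{2} \leq \frac{J+2}{T} < \frac16.$$
We fix samples for which the sum is less than $1/6$.

Now let $\varepsilon_i$ be independent and equal to $-1, 0, 1$ with probabilities $1/4, 1/2, 1/4$. The random variable $\prod_i u_i^{\varepsilon_i} = e(\alpha)$ takes values in $q^{-1}\mathbb{Z}[i]$, and $\mathbb{E}\,e(m\alpha) = \prod_i (1 + \re u_i^m)/2$. If $|B| = 2/(M+1)$, then Selberg's minorant has $\widehat{P}(0) = 1/(M+1)$ and $|\widehat{P}(m)| \leq \|P\|_{L^1} \leq 3/(M+1)$. Hence
$$ \mathbb{P}(\alpha \in B) \geq \mathbb{E}P(\alpha) \geq \frac{1}{M+1}\Big(1 - 6\sum_{m=1}^M \mathbb{E}\,e(m\alpha)\Big) > 0.$$
So every such arc contains a value of $\alpha$. Replacing $M$ by $7M$ finishes the proof.
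\end{proof}

\section{A Random Besicovitch Set}
\subsection{The Idea.} We cut $[0,1]$ into short intervals $I$ and let each of them move with its own velocity $\phi_I$. The intervals are disjoint at time $0$. We want them to occupy only a proportion $\sim 1/G$ of the line at any later time, without piling up too much. If the velocities are sums of $G$ independent increments along a tree, then the intervals that arrive at a given point form a critical branching process with $G$ generations. Such a process survives with probability $\sim 1/G$ and has exponential tails on the scale $G$.

Fix an integer $G \geq 2$, a real number $A \geq 10$ and an integer $b \geq 3AG$. For $2G \leq g \leq 3G$, the \textit{intervals of generation} $g$ are the $b^g$ intervals of length $b^{-g}$ that partition $[0,1]$. Those of generation $2G$ are \textit{roots}. Those of generation $3G$ are \textit{leaves}; they have length $\delta = b^{-3G}$ and are always denoted by $I$. To each $J$ that is not a root we attach an independent random variable $U_J$, uniform on $[0,1]$. We set
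$$ \phi_J = A\sum_{J' \supseteq J} |J'|\, U_{J'}, \qquad \mbox{so that} \qquad 0 \leq \phi_J \leq b^{-2G},$$
where the sum omits the root. For $X \in \mathbb{R}$ and $|s| \leq 1$, let
$$ Z(X,s) = \#\left\{ I : \dist(X - s\phi_I, I) \leq 10\delta \right\}.$$

\begin{lemma} Let $\tau = 1/(200G)$.
\begin{enumerate}
\item For all $X$ and $|s| \leq 1$ we have $\mathbb{E}\,e^{\tau Z(X,s)} \leq e^{88\tau}$.
\item If $100/A \leq |s| \leq 1$, then $\mathbb{P}(Z(X,s) \geq 1) \lesssim 1/G$.
\item If $X_1, X_2, \dots$ are $10b^{-2G}$-separated, then the $Z(X_i, s_i)$ are independent.
\end{enumerate}
\end{lemma}

\subsection{The proof.}
\begin{proof}[Proof of Lemma 1] Only roots within $2b^{-2G}$ of $X$ contribute to $Z(X,s)$, which gives (3).

Now fix $s$. Let $Z_J(z)$ be the number of leaves $I \subseteq J$ with
$$\dist(z - s(\phi_I - \phi_J), I) \leq 10\delta.$$
Then $Z(X,s)$ is the sum of the independent variables $Z_J(X)$ over all roots $J$. Moreover,
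\begin{equation}\label{eq:rec}
Z_J(z) = \sum_{J' \text{ child of } J} Z_{J'}\left(z - sA|J'|U_{J'}\right),
\end{equation}
and the terms on the right are independent.

\textit{Proof of (1).} The variables $\phi_I - \phi_J$ with $I \subseteq J$ all have the same law, and a real number is within $10\delta$ of at most $22$ leaves. Hence $f_J(z) = \mathbb{E}Z_J(z) \leq 22$. In the same way $\mathbb{E}Z(X,s) \leq 22$.

Define $\tau_{3G} = 2\tau$ and $\tau_{g} = \tau_{g+1}(1 + 22\tau_{g+1})$. Since $(1+88\tau)^{G+1} \leq 2$, we have $\tau_g \leq 4\tau$ for all $g \geq 2G-1$. We claim that, for $J$ of generation $g$,
$$\mathbb{E}\,e^{\tau Z_J(z)} \leq 1 + \tau_g f_J(z).$$
This is clear for leaves. If it holds for generation $g+1$, then \eqref{eq:rec} and the inequality $e^x \leq 1 + x + x^2$ for $0 \leq x \leq 1$ give
$$ \mathbb{E}\,e^{\tau Z_J(z)} \leq \exp\left(\tau_{g+1} f_J(z)\right) \leq 1 + \tau_g f_J(z).$$
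Multiplying over the roots gives $\mathbb{E}\,e^{\tau Z(X,s)} \leq \exp(22\tau_{2G}) \leq e^{88\tau}$.

\textit{Proof of (2).} If $J$ is not a leaf and $Z_J(z) \geq 1$, then
$$ \dist(z, J) \leq 2A|J|/b + 10\delta \leq |J|/G.$$
Let $J^+$ denote the $|J|/G$-neighborhood of $J$. Let $\pi_g$ be the supremum of $\mathbb{P}(Z_J(z) \geq 1)$ over all $z$ and all $J$ of generation $g$.

Fix $J$ of generation $g \leq 3G-2$. For each child $J'$, the point $z - sA|J'|U_{J'}$ is uniform on an interval $V$ of length at least $100|J'|$, and $V$ does not depend on the child. Let $p_{J'}$ be the probability that this point lies in $J'^+$. Then $p_{J'} \leq 1/50$. The sets $J'^+$ overlap only within $|J'|/G$ of their common endpoints, and at most $|V|/|J'| + 2$ of these overlaps meet $V$. Hence $\sum_{J'} p_{J'} \leq \kappa$, where $\kappa = 1 + 3/G$.

We use $1 - x \geq e^{-x-x^2}$ for $0 \leq x \leq 1/2$, and $1 - e^{-y} \leq y/(1+y/2)$ for $y \geq 0$. These give
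$$ \mathbb{P}(Z_J(z) \geq 1) \leq 1 - \prod_{J'} (1 - p_{J'}\pi_{g+1}) \leq \frac{y}{1+y/2}, \qquad y = \kappa\,\pi_{g+1}\Big(1 + \frac{\pi_{g+1}}{50}\Big).$$
It follows that
$$ \frac{1}{\pi_g} \geq \frac{1}{\kappa\,\pi_{g+1}} + \frac13.$$
Since $\kappa^G \leq e^3$, iterating $G-1$ times gives $\pi_{2G} \lesssim 1/G$. Finally, only $O(1)$ roots $J$ satisfy $X \in J^+$.
\end{proof}

\section{Proof of Theorem 2}
\subsection{The Idea.} This subsection is heuristic and is not used in the proof. For a lattice, the discrepancy of a disk of radius $r$ is $N^{1/4}$ times a sum over the normalized dual lattice, with weights $|k|^{-3/2}$ and phases $e(Rr|k|)$. The shell $|k| \sim \lambda$ has $\ell^2$-size $\lambda^{-1/2}$ and contains $\sim \lambda^2$ nearly independent phases. By varying $r$ one can align about $L$ of them. The shell thus contributes $\lambda^{-1/2}\min(\lambda, \sqrt{L})$, which can be as large as $L^{1/4}$. Montgomery's estimate prevents us from simply removing these frequencies.

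However, a circle feels the frequency $k$ only where its normal is parallel to $k$. We cut the square into thin vertical strips and rotate the lattice on the strip over $I$ by the angle $\phi_I$. Rotation preserves $|k|$, so it creates no new phases $e(Rr|k|)$. By Lemma 1, a given circle now misses all but a proportion $1/G$ of the frequencies, and meets each remaining one about $G$ times. This replaces $L^{1/4}$ by $(L/G)^{1/4}$.

The price is paid at low frequencies, where a single $k$ can pile up and contribute $(G/|k|)^{3/2}$. Horizontal frequencies are not compressed, because their wave fronts run along the strips. We therefore stretch the lattice by a factor $h$, so that all frequencies shorter than $h$ are horizontal. These contribute $h^{3/2}$. Balancing
$$ h^{3/2}, \qquad (G/h)^{3/2} \qquad \mbox{and} \qquad (L/G)^{1/4}$$
leads to $h \approx L^{1/8}$, $G \approx L^{1/4}$ and the exponent $3/16$.

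We need one stationary phase estimate. We write $\xi' = \xi/|\xi|$.

\begin{lemma} Let $\chi \in C_c^{\infty}(\mathbb{R}^2)$, $|\xi| \geq 1$ and $0 < r \leq 1$. Then
\begin{align*}
\int_{D(x,r)} \chi(y)\, e(\langle \xi, y\rangle)\, dy &= \frac{\sqrt{r}}{2\pi|\xi|^{3/2}} \sum_{\pm} \chi(x \pm r\xi')\, e\big(\langle \xi, x\rangle \pm (r|\xi| - \tfrac38)\big) \\
&\quad + O\Big(|\xi|^{-2}\int_{\mathbb{R}^2} (1 + |\zeta|^2)\,|\widehat{\chi}(\zeta)|\, d\zeta\Big).
\end{align*}
\end{lemma}
\begin{proof} For all $u > 0$ we have $J_1(u) = \sqrt{2/(\pi u)}\cos(u - 3\pi/4) + O(1/u)$. The Fourier transform of the indicator function of $D(0,r)$ is therefore
$$ \varphi(\xi) = \frac{rJ_1(2\pi r|\xi|)}{|\xi|} = \frac{\sqrt{r}}{2\pi|\xi|^{3/2}}\sum_{\pm} e\big(\pm(r|\xi| - \tfrac38)\big) + O(|\xi|^{-2}).$$
For $|\zeta| \leq |\xi|/2$ we have $|\xi + \zeta| = |\xi| + \langle \xi', \zeta\rangle + O(|\zeta|^2/|\xi|)$, and so
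$$ \varphi(\xi + \zeta) = \frac{\sqrt{r}}{2\pi|\xi|^{3/2}}\sum_{\pm} e\big(\pm(r|\xi| - \tfrac38 + r\langle \xi', \zeta\rangle)\big) + O\Big(\frac{1+|\zeta|^2}{|\xi|^2}\Big).$$
For $|\zeta| > |\xi|/2$ the same formula is trivial, since both $\varphi$ and the main term are bounded. Now multiply by $\widehat{\chi}(\zeta)\, e(\langle \xi + \zeta, x\rangle)$ and integrate in $\zeta$.
\end{proof}

\subsection{The proof.}
\begin{proof}[Proof of Theorem 2] Let $N$ be large and set
$$ G = \lceil L^{1/4}\ell^{-3/2} \rceil, \quad H = G\ell^3, \quad h = \lceil G^{1/2}\ell \rceil, \quad A = L^7, \quad b = \lceil L^8 \rceil, \quad \eta = L^{-4}.$$
Then $b \geq 3AG$, and $\delta = b^{-3G}$ satisfies $\log(1/\delta) \lesssim G\ell$. In particular $1/\delta = N^{o(1)}$, while $b^{-2G}$ is smaller than any fixed power of $1/L$. We also note that
\begin{equation}\label{eq:balance}
h^{3/2} \sim h^{-3/2}G^{1/2}H \sim (L/G)^{1/4} \sim \Phi.
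\end{equation}

\textit{Step 1. The measure.} Let $\Gamma = h^{-1}\mathbb{Z} \times h\mathbb{Z}$. Its dual lattice is $\Gamma^* = h\mathbb{Z} \times h^{-1}\mathbb{Z}$. Fix a smooth radial probability density $\psi$ supported in the unit disk, and put
$$ F(u) = \sum_{\gamma \in \Gamma^*} L^2\psi(L(u - \gamma)) = \sum_{k \in \Gamma} \widehat{\psi}(k/L)\, e(\langle k, u\rangle).$$
Apply Theorem 3 with $M = 1/\delta$. This gives $q$ with $\log q \lesssim H$. With $\phi_I$ as in \S 3, choose for each leaf $I$
$$ \omega_I \in q^{-1}\mathbb{Z}[i] \qquad \mbox{with} \qquad |\omega_I| = 1 \quad \mbox{and} \quad |\omega_I - e^{i\phi_I}| \leq \delta.$$
Let $v_I$ be independent and uniform on $\mathbb{R}^2/\Gamma^*$, and independent of the angles.

Let $0 \leq \chi_I \leq 1$ be a smooth function supported in the strip $I \times [0,1]$. We require that $\chi_I = 1$ at all points of the strip with distance at least $\eta\delta$ from its boundary, and that its derivatives of order $j$ are $O_j((\eta\delta)^{-j})$. Define
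$$ F_I(y) = F(R\,\overline{\omega_I}\,y + v_I) \qquad \mbox{and} \qquad d\rho = N\Big(1 + \sum_I \chi_I\,(F_I - 1)\Big)\, d\sigma.$$
This is a nonnegative measure. The function $NF_I$ is a sum of bumps of mass $1$ and radius $1/(LR)$, centered on a translate of the lattice $R^{-1}\omega_I\Gamma^*$.

\textit{Step 2. Reduction to an exponential sum.} It suffices to consider disks $D(x,r)$ with $x \in [-1,2]^2$ and $0 < r \leq 1$. For $k \in \Gamma \setminus \{0\}$ and $p \in \mathbb{R}^2$ let
$$ c_k(x,r,p) = \sum_I \chi_I(x + r\omega_I k')\, e\big(\langle \omega_I k, p\rangle + \langle k, v_I\rangle\big),$$
and let
$$ S(x,r) = \sum_{k \in \Gamma \setminus \{0\}} \frac{\widehat{\psi}(k/L)}{|k|^{3/2}}\, e(Rr|k|)\, c_k(x,r,Rx).$$
We expand $F_I - 1$ in its Fourier series and apply Lemma 2 with $\xi = R\omega_I k$. The term with the minus sign for $k$ is the complex conjugate of the term with the plus sign for $-k$. After multiplication by $N = R^2$, the error terms add up to at most
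$$ \delta^{-O(1)} \sum_{k \neq 0} |\widehat{\psi}(k/L)|\,|k|^{-2} = N^{o(1)}.$$
Therefore
$$ |(\rho - N\sigma)(D(x,r))| \leq N^{1/4}\sqrt{r}\,|S(x,r)| + N^{o(1)}.$$
We will choose the $\phi_I$ and the $v_I$ so that
\begin{equation}\label{eq:goal}
\sqrt{r}\,|S(x,r)| \lesssim \Phi \qquad \mbox{for all } x, r.
\end{equation}

\textit{Step 3. Choosing the rotations.} Write $k' = e^{i\theta_k}$. Call $I$ \textit{active for $k$ at $(x,r)$} if $\chi_I(x + r\omega_I k') \neq 0$. This depends only on the direction of $k$. Since $\phi_I^2 \leq \delta$, we have
$$ \left|\re(\omega_I k') - (\cos\theta_k - \phi_I\sin\theta_k)\right| \leq 2\delta.$$
Hence an active $I$ satisfies
\begin{equation}\label{eq:active}
\dist(X_k - s_k\phi_I, I) \leq 2\delta, \qquad \mbox{where} \quad X_k = x_1 + r\cos\theta_k, \quad s_k = r\sin\theta_k.
\end{equation}
If $k$ is horizontal, then $s_k = 0$, and so at most $6$ leaves are active.

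By Lemma 1(1), $\mathbb{P}(Z(X,s) > t) \leq 2e^{-\tau t}$. We take a union bound over the $e^{O(H)}$ points $(X,s) \in \delta\mathbb{Z}^2$ with $|X| \leq 4$ and $|s| \leq 1$. Rounding $(X_k, s_k)$ to such a point changes the distance in \eqref{eq:active} by at most $2\delta$. Thus, with probability at least $9/10$,
\begin{equation}\label{eq:one}
\mbox{for all $k, x, r$, the number of active leaves is $\lesssim GH$.}
\end{equation}

For $\lambda \in \{h, 2h, 4h, \dots\}$ with $\lambda \leq L^2$, consider the primitive vectors $k \in \Gamma$ with $\lambda \leq |k| < 2\lambda$. Those with $k_2 > 0$ form a \textit{block of size} $\lambda$, and so do those with $k_2 < 0$. A block $\mathcal{K}$ has $O(\lambda^2)$ elements. Two different vectors of a block have a nonzero integer determinant, so their directions differ by at least $1/(4L^4)$. Hence, for different $k, \tilde{k} \in \mathcal{K}$,
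$$ |\cos\theta_k - \cos\theta_{\tilde{k}}| \gtrsim L^{-8} \qquad \mbox{and} \qquad |\sin\theta_k| \geq \frac{1}{2L^2}.$$
Suppose that $r \geq L^{-4}/2$. Then the points $X_k$ with $k \in \mathcal{K}$ are $10b^{-2G}$-separated, and $|s_k| \geq 100/A$. In particular, by \eqref{eq:active}, no leaf is active for two vectors of the same block.

By Lemma 1, the variables $Z_k = Z(X_k, s_k)$ with $k \in \mathcal{K}$ are independent, and
$$ \mathbb{E}\exp\Big(\tau\sum_{k \in \mathcal{K}} Z_k\Big) \leq e^{C\tau\lambda^2}, \qquad \mathbb{E}\exp\big(\#\{k \in \mathcal{K} : Z_k \geq 1\}\big) \leq e^{C\lambda^2/G}.$$
We apply Markov's inequality and take a union bound over all blocks and all $(x_1, r) \in \delta\mathbb{Z}^2$ with $-1 \leq x_1 \leq 2$ and $L^{-4}/2 \leq r \leq 1$. Rounding $(x_1, r)$ to this grid changes the distance in \eqref{eq:active} by at most $3\delta$. So the following holds with probability at least $9/10$. For every block $\mathcal{K}$ of size $\lambda$ and every
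$$(x,r) \in \Omega = [-1,2]^2 \times [L^{-4}, 1],$$
we have
\begin{align}
\#\{(k,I) : k \in \mathcal{K},\ I \mbox{ is active for } k\} &\leq W_\lambda := C(\lambda^2 + GH), \label{eq:W}\\
\#\{k \in \mathcal{K} : \mbox{some } I \mbox{ is active for } k\} &\leq B_\lambda := C(\lambda^2/G + H). \label{eq:B}
\end{align}
We fix angles $\phi_I$ for which \eqref{eq:one}, \eqref{eq:W} and \eqref{eq:B} hold.

\textit{Step 4. Choosing the translations.} For a block $\mathcal{K}$ of size $\lambda$ and an integer $1 \leq j \leq L^2$, let
$$ S_{j,\mathcal{K}}(x,r) = \sum_{k \in \mathcal{K}} \frac{\lambda^{3/2}\,\widehat{\psi}(jk/L)}{|k|^{3/2}}\, e(Rrj|k|)\, c_{jk}(x,r,Rx).$$
The coefficients have modulus at most $1$. We claim that, with positive probability,
\begin{equation}\label{eq:block}
|S_{j,\mathcal{K}}(x,r)| \lesssim \sqrt{W_\lambda \min(B_\lambda, L)} \qquad \mbox{for all } j,\ \mathcal{K} \mbox{ and } (x,r) \in \Omega.
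\end{equation}

Fix $(x,r) \in \Omega$ and $p$, and consider any linear combination of the real and imaginary parts of the $c_{jk}(x,r,p)$, $k \in \mathcal{K}$, with fixed coefficients in $[-1,1]$. Each leaf occurs for at most one $k$, and $e(\langle jk, v_I\rangle)$ has mean zero. So the combination is a sum of at most $W_\lambda$ independent centered terms bounded by $2$. By Hoeffding's inequality,
\begin{equation}\label{eq:hoeff}
\mbox{it exceeds $t$ in modulus with probability at most } 2e^{-t^2/(8W_\lambda)}.
\end{equation}

We use this in two ways. First, $S_{j,\mathcal{K}}$ has Lipschitz constant at most $N$. We apply \eqref{eq:hoeff} to its real and imaginary parts on a $1/N$-net of $\Omega$, which has $e^{O(L)}$ points. With probability at least $9/10$, this gives $|S_{j,\mathcal{K}}| \lesssim \sqrt{W_\lambda L}$ on $\Omega$ for all $j$ and $\mathcal{K}$.

Second, we discard the phases $e(Rrj|k|)$ and treat $p$ as a free variable:
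$$ |S_{j,\mathcal{K}}(x,r)| \leq \sup_p \Sigma(x,r,p), \qquad \Sigma = \sum_{k \in \mathcal{K}} \big(|\re c_{jk}| + |\im c_{jk}|\big).$$
Since $\omega_I k \in (qh)^{-1}\mathbb{Z}[i]$, the function $\Sigma$ is periodic in $p$ with respect to $qh\mathbb{Z}^2$. Its Lipschitz constant in $(x,r,p)$ is at most $\delta^{-3}$. It therefore suffices to bound $\Sigma$ on a $\delta^3$-net of $\Omega \times [0,qh]^2$, and this net has only $e^{O(H)}$ points. By \eqref{eq:B}, at each point of the net $\Sigma$ is the maximum of at most $4^{B_\lambda}$ combinations with coefficients $\pm 1$. There are at most $L^3 \leq e^H$ pairs $(j, \mathcal{K})$, and $H \lesssim B_\lambda$. So \eqref{eq:hoeff} and a union bound give, with probability at least $9/10$, that $\Sigma \lesssim \sqrt{W_\lambda B_\lambda}$ everywhere, for all $j$ and $\mathcal{K}$.

This proves the claim. We fix translations for which \eqref{eq:block} holds.

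\textit{Step 5. Summing up.} The lattice $\Gamma$ has $O(\lambda^2)$ points in a disk of radius $\lambda \geq h$ about the origin, and its nonzero vectors shorter than $h$ are horizontal. Together with \eqref{eq:one} and the rapid decay of $\widehat{\psi}$, this gives the crude bound
$$|S(x,r)| \lesssim GH\,(h^{3/2} + L^{1/2}) \lesssim L^{2}.$$
This proves \eqref{eq:goal} for $r \leq L^{-4}$. For the same reasons, the terms of $S$ with $|k| > L^2$ contribute $O(1)$ in absolute value.

Now let $(x,r) \in \Omega$. The horizontal vectors $k = (a/h, 0)$ have at most $6$ active leaves each, so they contribute
$$ \lesssim \sum_{a \geq 1} (h/a)^{3/2} \lesssim h^{3/2}.$$
Every other vector of length at most $L^2$ can be written uniquely as $jk$, with $j \leq L^2$ and $k$ in a block. By \eqref{eq:block},
$$ |S(x,r)| \lesssim h^{3/2} + \sum_{j \geq 1} j^{-3/2} \sum_{\lambda} \lambda^{-3/2}\sqrt{(\lambda^2 + GH)\min(\lambda^2/G + H,\ L)},$$
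where $\lambda$ runs over $h, 2h, 4h, \dots$. The terms with $\lambda^2 \leq GH$ are $\lesssim \lambda^{-3/2}G^{1/2}H$, and they add up to $O(h^{-3/2}G^{1/2}H)$. The remaining terms are
$$ \lesssim \min\big( (\lambda/G)^{1/2},\ (L/\lambda)^{1/2} \big),$$
and they add up to $O((L/G)^{1/4})$. By \eqref{eq:balance}, this proves \eqref{eq:goal}. Hence $\|\rho - N\sigma\| \lesssim N^{1/4}\Phi$.

\textit{Step 6. The decomposition.} Let $\rho_1, \dots, \rho_n$ be all the bumps of the functions $NF_I$ whose support lies in the corresponding set $\{\chi_I = 1\}$. The density of $\rho$ equals $NF_I$ on that set, so $\nu = \rho - \sum_i \rho_i$ is nonnegative.

The cells of the lattice $R^{-1}\omega_I\Gamma^*$ have area $1/N$ and diameter at most $2h/R$, which is much smaller than $\eta\delta$. Counting the cells that meet the part of each strip at distance at least $2\eta\delta$ from its boundary gives $n \geq (1 - O(\eta))N$. A disk of radius $1$ covers $Q$, so $\rho(Q) = N + O(N^{1/4}\Phi)$. Thus $\nu(Q) \lesssim \eta N = NL^{-4}$.
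\end{proof}

\section{Proof of Theorem 1}
\subsection{The Idea.} We replace each bump by a random point. The bumps are $L$ times smaller than the cells in Beck's construction. A circle therefore cuts $L$ times fewer of them, which exactly pays for the union bound. The remainder $\nu$ has small mass, and a general bound suffices for it. The following lemma is due to Matou\v{s}ek, Welzl \& Wernisch \cite{mww}; we recall how it follows from their coloring theorem.

\begin{lemma} Let $\nu$ be an absolutely continuous measure on $Q$ with total mass $\mu$. Then there is a set $Y \subset Q$ of $\lfloor \mu \rfloor$ points such that, for all disks $D$,
$$ |\#(Y \cap D) - \nu(D)| \lesssim 1 + \mu^{1/4}\log(2 + \mu).$$
\end{lemma}
\begin{proof} We may assume that $\mu$ is a positive integer. Any $m$ circles divide the plane into $O(m^2)$ parts. By \cite{mww}, every set of $2n$ points in the plane therefore has a two-coloring whose discrepancy on disks is $O(n^{1/4}\log(2n))$. Some disk contains all the points, so we can make the two color classes equal in size without changing the order of this bound.

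Take $2^k\mu$ independent samples from $\nu/\mu$ and give each of them weight $2^{-k}$. For large $k$, the Vapnik--Chervonenkis theorem shows that they can be chosen to approximate $\nu(D)$ within $1$ for all disks. Now pass to one color class and double the weights, and do this $k$ times. The total error is
$$ \lesssim 1 + \sum_{j \geq 0} 2^{-j}(2^j\mu)^{1/4}\log(2^{j+1}\mu) \lesssim \mu^{1/4}\log(2+\mu). \qedhere$$
\end{proof}

\subsection{The proof.}
\begin{proof}[Proof of Theorem 1] We may assume that $N$ is large. Take $\rho$ from Theorem 2, and choose independent points $y_i$ with law $\rho_i$.

Let $D$ be a disk of radius $r \leq 3/4$. If $0 < \rho_i(D) < 1$, then $\rho_i$ is supported within $2/(LR)$ of the circle $\partial D$. This neighborhood of the circle is a disk or a difference of two disks, up to a null set. So the number of such $i$ is at most
$$ O\Big(\frac{N}{LR}\Big) + 2\|\rho - N\sigma\| \lesssim \frac{R}{L}.$$
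By Hoeffding's inequality, for a large constant $C$,
$$ \Big| \#\{i : y_i \in D\} - \sum_i \rho_i(D) \Big| \leq C\sqrt{R} = CN^{1/4}$$
with probability at least $1 - N^{-4}$. We can therefore choose the $y_i$ so that this holds for all $O(N^3)$ disks with center in $N^{-1}\mathbb{Z}^2 \cap [-1,2]^2$ and radius in $N^{-1}\mathbb{Z} \cap (0, 3/4]$.

We add the points that Lemma 3 provides for $\nu$. Their error is
$$\lesssim (NL^{-4})^{1/4}L = N^{1/4}.$$
We now have $\rho(Q) + O(1) = N + O(N^{1/4}\Phi)$ points, and we may assume that they are distinct and lie in the interior of $Q$. We add or delete points arbitrarily until there are exactly $N$. The resulting set has discrepancy $O(N^{1/4}\Phi)$ with respect to $N\sigma$ on all the disks above.

Every disk of radius at most $1/2$ that meets $Q$ lies between two of these disks whose areas differ by $O(1/N)$; the smaller one may be empty. So the same bound holds for all planar disks of radius at most $1/2$. Finally, a disk in $\mathbb{T}^2$ corresponds to the intersection of $Q$ with a bounded number of translates of a planar disk, and these overlap at most in points of tangency. Hence $\Delta(N) \lesssim N^{1/4}\Phi$.
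\end{proof}

\end{document}
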